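\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Incomplete Ricci flows, cone angles \\ and Beurling-Carleson sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A metric on a non-compact surface starts exactly one Ricci flow that is complete at all positive times, but it may start many incomplete ones. Isenberg, Mazzeo and Sesum asked how boundary conditions select among these flows.

We answer this question for metrics of finite area on finitely punctured compact surfaces. With no assumption on its behaviour at the punctures, every Ricci flow has time-integrated cone angles and is determined by them. Arbitrary bounded measurable cone angles can be prescribed until the area runs out.

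On a surface with a Green's function, we classify the flows that lose a finite amount of Green-weighted area. Together with their weak limits, they are in bijection with an explicit class of measures on the product of the Martin boundary and the time interval. For the Euclidean or hyperbolic disk, a measure occurs if and only if its projection to the circle is carried by countably many Beurling-Carleson sets.
\end{abstract}

\section{Introduction}

A {\em Ricci flow} on a non-compact Riemann surface $M$ is a smooth family of conformal metrics $g(t)$, $0\le t<T$, with $\partial_t g=-2K_g\,g$. If $g=u|dz|^2$ in a local coordinate, this is the logarithmic diffusion equation
\begin{equation}
\label{eq:log}
\partial_t u=\Delta\log u.
\end{equation}
G.~Giesen and P.~Topping \cite{GT} proved that every smooth conformal metric $g_0$ starts a flow $g_{\max}(t)$ which is complete for $t>0$ and lies above all other flows from $g_0$. Topping \cite{top15} then showed that no other flow from $g_0$ is complete for all $t>0$. The incomplete flows are far from unique. J.~Isenberg, R.~Mazzeo and N.~Sesum \cite[Section 4]{IMS} posed the problem of finding the boundary conditions that can be imposed on an incomplete surface, and of understanding how they determine the flow.

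We solve this problem for punctured surfaces of finite area. On surfaces with a Green's function, we solve it for the flows that stay close to $g_{\max}$ in area. Throughout, $g_0$ is fixed and flows start at $g_0$ unless stated otherwise. We study a flow through its {\em lag}
$$
W(z,t)=\int_0^t\log\frac{g_{\max}(s)}{g(s)}(z)\,ds .
$$
A {\em weak flow} is a limit of lags of Ricci flows defined on domains that exhaust $M$. The precise definition is in Section \ref{sec:weak}. Weak flows are needed to obtain bijections, because a limit of smooth flows can lose area in an instant.

\subsection{Punctured surfaces}

Let $M=X\setminus\{p_1,\dots,p_N\}$, where $X$ is a compact Riemann surface and $N\ge1$. In a coordinate centered at $p_j$, write $g=u|dz|^2$ and set
\begin{equation}
\label{eq:theta}
\Theta_j(t)=\lim_{r\to0}\frac{1}{2\log r}\int_0^t\!\int_0^{2\pi}\log\bigl(r^2u(re^{i\theta},s)\bigr)\,d\theta\,ds .
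\end{equation}
If $g(s)$ has a cone point of angle $\alpha(s)$, in the sense that $u\asymp|z|^{\alpha(s)/\pi-2}$, then $\Theta_j(t)=\int_0^t\alpha(s)\,ds$. We call $\Theta_j$ the {\em integrated cone angle}. For a weak flow, one replaces $\int_0^t\log u$ by $\int_0^t\log u_{\max}-W$.

\begin{theorem}
\label{punctured}
Suppose that $g_0$ has finite area.

{\em (i)} For every Ricci flow, the limits {\em (\ref{eq:theta})} exist. The functions $\Theta_j$ are non-decreasing, right-continuous and vanish at $0$, and
\begin{equation}
\label{eq:area}
\area g(t)=\area g_0-4\pi\chi(M)\,t-2\sum_{j=1}^N\Theta_j(t).
\end{equation}
Two Ricci flows with the same integrated cone angles coincide.

{\em (ii)} Let $\Theta_1,\dots,\Theta_N$ be non-decreasing right-continuous functions which vanish at $0$ and make the right side of {\em (\ref{eq:area})} positive on $[0,T)$. Then they are the integrated cone angles of exactly one weak flow. If they are locally Lipschitz on $[0,T)$, this weak flow is a smooth Ricci flow.
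\end{theorem}

The plane is the case of a sphere with one puncture:

\begin{corollary}
A smooth positive solution of {\em (\ref{eq:log})} on $\mathbb R^2\times[0,T)$ with integrable initial data is determined by these data and by the function $t\mapsto\int_{\mathbb R^2}u(\cdot,t)$.
\end{corollary}

\subsection{Surfaces with a Green's function}

Now let $M$ be any Riemann surface with a Green's function $G$, and fix a point $o\in M$. We write $\partial_1M$ for the minimal Martin boundary and $P_\xi$ for the Martin kernels, with $P_\xi(o)=1$. For a measure $\mu$, we put $P_\mu=\int P_\xi\,d\mu(\xi)$. A Ricci flow is {\em nearly-maximal} if
\begin{equation}
\label{eq:nm}
\int_M G(o,z)\,\bigl(dA_{g_{\max}(t)}-dA_{g(t)}\bigr)<\infty,\qquad 0<t<T.
\end{equation}
As we will see, this says that the subharmonic function $W(\cdot,t)$ has a least harmonic majorant $h_t=P_{\mu_t}$, and it forces $h_t\to0$ as $t\to0$. For a weak flow, we take these two properties as the definition. The measures $\mu_t$ increase with $t$, so the formula
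$$
\nu\bigl(B\times(0,t]\bigr)=\lim_{s\downarrow t}\mu_s(B)
$$
defines a measure on $\partial_1M\times(0,T)$, the {\em deficiency measure} of the flow.

An open set $\Omega\subset M$ is {\em thick} at $\xi\in\partial_1M$ if $M\setminus\Omega$ is minimally thin at $\xi$. It has {\em finite exit time} for a metric $g$ if there is a smooth function $\tau\ge0$ on $\Omega$ with $\Delta_g\tau\le-1$. We call a Borel set $E\subset\partial_1M$ a {\em Carleson set of $g_0$} if some open set with finite exit time for $g_{\max}(1)$ is thick at every point of $E$.

\begin{theorem}
\label{green}
Let $g_0$ be any smooth conformal metric on a Riemann surface with a Green's function.

{\em (i)} A nearly-maximal flow, smooth or weak, is determined by its deficiency measure.

{\em (ii)} Let $\nu\ge0$ be a measure on $\partial_1M\times(0,T)$ which is finite on $\partial_1M\times(0,t]$ for each $t<T$. It is the deficiency measure of a nearly-maximal weak flow if and only if it is concentrated on $E\times(0,T)$, where $E$ is a countable union of Carleson sets of $g_0$.

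{\em (iii)} If in addition $\nu\le\omega\otimes dt$ for a finite measure $\omega$, then this weak flow is a smooth Ricci flow.
\end{theorem}

\subsection{The unit disk}

On the unit disk $\mathbb D$, the deficiency measure of a nearly-maximal Ricci flow is the weak limit of $\frac1{2\pi}\log(g_{\max}/g)(re^{i\theta},t)\,d\theta\,dt$ as $r\to1$. Recall that a closed set $E\subset\partial\mathbb D$ is a {\em Beurling-Carleson set} if $\log\dist(\cdot,E)$ is integrable on the circle.

\begin{theorem}
\label{disk}
Suppose that $M=\mathbb D$ and $g_0$ is at most a constant multiple of the hyperbolic metric. Then Theorem \ref{green} holds with Beurling-Carleson sets in place of Carleson sets of $g_0$.
\end{theorem}

The set $E$ may not depend on time. For instance, $\delta_1\otimes dt$ is the deficiency measure of a smooth flow. On the other hand, no flow has deficiency measure $\delta_{e^{it}}\,dt$, because Beurling-Carleson sets have zero length. Thus a boundary singularity can stand still but cannot slide along the circle.

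\begin{remark}
Theorem \ref{punctured} describes all flows from $g_0$, but Theorem \ref{green} describes only those which satisfy (\ref{eq:nm}). It omits, for example, the solutions of the classical Dirichlet problem on the disk. We do not treat the remaining surfaces without a Green's function, and our conditions for a weak flow to be smooth are only claimed to be sufficient.
\end{remark}

\section{Notes and references}

\subsection{Logarithmic diffusion}

On the plane, the maximal solution loses area at the rate $4\pi$. P.~Daskalopoulos and M.~del Pino \cite{DdP} found solutions for every larger constant rate. J.~L.~V\'azquez, J.~R.~Esteban and A.~Rodr\'iguez \cite{VER} showed that radial solutions can be selected by their flux at infinity, and K.~M.~Hui \cite{hui} constructed non-radial solutions with variable flux. For non-maximal solutions, the uniqueness theorems known to us assume radial symmetry or pointwise asymptotics at infinity.

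\subsection{Conical singularities}

H.~Yin \cite{yin} and R.~Mazzeo, Y.~Rubinstein and N.~Sesum \cite{MRS} constructed flows which preserve the angles of a conical metric. The second paper also gives short-time existence when the angles vary smoothly in $(0,2\pi)$. Topping \cite{top12} constructed flows which close up a cusp. All of these are instances of Theorem \ref{punctured}, which shows in addition that the cone angles are the only freedom available.

\subsection{Potentials}

The lag is the difference of two K\"ahler potentials. Potentials were used for uniqueness on open surfaces by Topping and H.~Yin \cite{TY}, and Step 1 of Lemma \ref{initial} is a form of the uniqueness theorem for complete flows of \cite{top15,TY}. Rescaling time, taking convex combinations with a barrier, and bounding the time derivative of a potential by the maximum principle are familiar devices for the K\"ahler-Ricci flow, see \cite{GZ,GLZ}.

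\subsection{The Gauss curvature equation}

O.~Ivrii \cite{ivr} proved that nearly-maximal solutions of $\Delta u=e^{2u}$ on the disk correspond to measures on countable unions of Beurling-Carleson sets. This is the elliptic counterpart of Theorem \ref{disk}, and our terminology follows \cite{ivr,IN}. We use two techniques of Ivrii and A.~Nicolau \cite{IN}. One is to show that boundary mass survives a limit by working in a thick subdomain. The other is to pass from an area bound to Beurling-Carleson sets by counting heavy dyadic arcs.

\section{Background on the Ricci flow}

Fix a smooth conformal metric $\gamma$ on $M$, with Laplacian $\Delta$ and area element $dA$. A dot denotes the time derivative, and we abbreviate $W(\cdot,t)$ to $W(t)$. The family $U\gamma$ is a Ricci flow if and only if
\begin{equation}
\label{eq:U}
\dot U=\Delta\log U-2K_\gamma .
\end{equation}
We write $g_{\max}=V\gamma$. When $M$ has a complete conformal metric of curvature $-1$, we denote it by $H\gamma$. In that case $2tH$ solves (\ref{eq:U}).

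\subsection{The maximal flow}

The following facts are in \cite[Theorem 1.3 and Lemma 2.1]{GT} and \cite[Section 3]{top14}. The curvature bound is due to B.-L.~Chen \cite{chen}.

\begin{theorem}
\label{maximal}
The flow $g_{\max}$ exists for $0\le t<T_{\max}$, where $T_{\max}=\area g_0/4\pi$ if $M=\mathbb C$ and $T_{\max}=\infty$ otherwise. It is complete for $t>0$ and has the following properties.

{\em (a)} A Ricci flow on $[a,b)$ which lies below $g_{\max}$ at time $a$ stays below it, and $b\le T_{\max}$.

{\em (b)} Its curvature is at least $-1/(2t)$. Equivalently, $V(t)/t$ is non-increasing.

{\em (c)} If $H$ exists, then $V\ge2tH$. If moreover $V(0)\le CH$, then $V\le(2t+C)H$.
\end{theorem}

From now on, $T\le T_{\max}$.

\subsection{The lag equation}

Subtract the equations for $V$ and $U$ and integrate in time. This gives $\Delta W=V-U$, that is,
\begin{equation}
\label{eq:lag}
\Delta W=V\bigl(1-e^{-\dot W}\bigr).
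\end{equation}
By a {\em classical solution} we mean a smooth solution of (\ref{eq:lag}) with $W(0)=0$ and $\dot W\ge0$. Differentiating in $t$ shows that a classical solution is the lag of the Ricci flow $U=Ve^{-\dot W}$. A {\em supersolution} is a smooth function $S$ with $\Delta S\le V(1-e^{-\dot S})$.

\begin{lemma}[Comparison principle]
\label{comparison}
Let $D\Subset M$. Suppose that $W$ is a solution and $S$ is a supersolution on $D\times(a,b]$, both continuous on $\overline D\times[a,b]$. If $W\le S$ at $t=a$ and on $\partial D\times[a,b]$, then $W\le S$ throughout.
\end{lemma}

\begin{proof}
Otherwise, for small $\delta>0$, the function $W-S-\delta(t-a)$ has a positive maximum in $D\times(a,b]$. There $\dot W>\dot S$ and $\Delta W\le\Delta S$. This is impossible, since the right side of (\ref{eq:lag}) is strictly increasing in $\dot W$.
\end{proof}

Adding a time-independent harmonic function preserves supersolutions. So does taking convex combinations, since $1-e^{-x}$ is concave. Finally, if $W$ is a classical solution and $\lambda>1$, then
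\begin{equation}
\label{eq:dilation}
\lambda^{-1}W(z,\lambda t)\quad\text{is a supersolution,}
\end{equation}
because $\lambda^{-1}V(\lambda t)\le V(t)$.

\begin{lemma}
\label{dirichlet}
Let $D\Subset M$ be a smooth domain. Let $\phi$ be a smooth function on $\partial D\times[0,T)$ which is non-decreasing in $t$ and vanishes for small $t$. Then there is a classical solution on $\overline D\times[0,T)$ with boundary values $\phi$.
\end{lemma}

\begin{proof}
We solve (\ref{eq:U}) with initial values $V(0)$ and boundary values $Ve^{-\dot\phi}$. For small $t$, the solution is $V$ itself. The maximum principle gives $U\le V$. On a compact time interval, it also keeps $U\gamma$ above a small multiple of a flat conformal metric on $\overline D$, which is a stationary flow. The equation therefore stays uniformly parabolic, and the solution persists by \cite[Chapter V]{LSU}.
\end{proof}

To produce such boundary values, we fix smooth probability densities $\rho_n$ supported in $(1/n,2/n)$. Let $f\ge0$ be non-decreasing on $[0,T)$, and extend it by $0$ to negative times. Then $f*\rho_n$ is smooth, non-decreasing and zero for small $t$, and it lies between $f(t-2/n)$ and $f(t)$.

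\subsection{Weak flows}
\label{sec:weak}

A {\em weak flow} is a function $W:M\times[0,T)\to[0,\infty)$, right-continuous in $t$ and with $W(0)=0$, which has the following property. There are classical solutions $W_n$ on $M_n\times[0,T_n)$, where the domains $M_n$ exhaust $M$ and $T_n\to T$, such that $W_n(t)\to W(t)$ locally uniformly for all but countably many $t$. We call the times of convergence {\em regular}.

The lag of a Ricci flow is a weak flow. Every weak flow is non-decreasing in $t$. By right-continuity and interior elliptic estimates, $W(t)$ is continuous and satisfies $0\le\Delta W(t)\le V(t)$ for every $t$. Its metric is $g(t)=(V-\Delta W)\gamma$, which may vanish in places.

\begin{lemma}
\label{compactness}
Let $W_n$ be classical solutions on $M_n\times[0,T)$, where the $M_n$ exhaust $M$. Suppose that they are locally uniformly bounded, and that $\limsup_nW_n(z,t)\to0$ as $t\to0$ for each $z$.

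{\em (i)} A subsequence converges to a weak flow.

{\em (ii)} Suppose also that $\dot W_n\le C\log(2+1/t)$ on each compact subset of $M\times[0,T)$, with $C$ independent of $n$. Then the limit is the lag of a smooth Ricci flow.
\end{lemma}

\begin{proof}
(i) Since $0\le\Delta W_n\le V$, the functions $W_n$ are locally equicontinuous in $z$. Apply Helly's selection theorem at a countable dense set of points $z$. Along a subsequence, $W_n(t)$ then converges locally uniformly for every $t$. Making the limit right-continuous changes it at only countably many times.

(ii) It is enough to bound $w=\dot W_n$ locally near $t=0$. The functions $U=Ve^{-w}$ will then be locally bounded above and below, and the estimates of \cite{LSU} will control all their derivatives up to $t=0$.

Let $\mathcal L=\partial_t-U^{-1}\Delta$. From (\ref{eq:lag}) and its time derivative,
\begin{equation}
\label{eq:L}
\mathcal LW_n=w+1-e^w,\qquad \mathcal Lw=-(\dot V/V)(e^w-1).
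\end{equation}
Fix a cutoff $0\le\zeta\le1$ with compact support and put $\ell=\log(1/t)$. Near $\supp\zeta$, for small $t$, we have $w\le C\ell$ and $W_n\le Ct\ell$. The gradient estimate for the Poisson equation on disks of radius $(t\ell)^{1/2}$ gives $|\nabla W_n|\le C(t\ell)^{1/2}$.

Consider a maximum point of $Z=\zeta w+t^{-1/2}W_n$ on $\supp\zeta\times[0,t_*]$. Suppose that $\zeta w>3$ there. Then $t>0$, $w>3$ and $1/\zeta\le C\ell$, so $\nabla Z=0$ yields $|\nabla w|\le C\ell^2$. Hence
$$
0\le\mathcal LZ\le C\ell^2e^w+t^{-1/2}(w+1-e^w)\le\bigl(C\ell^2-\tfrac12t^{-1/2}\bigr)e^w .
$$
This is false if $t_*$ is small, independently of $n$. So $\zeta w\le3$ at the maximum point, and $Z$ is bounded independently of $n$.
\end{proof}

\section{Punctured surfaces}

In this section, we prove Theorem \ref{punctured}. Choose disjoint closed coordinate disks $\{|z|\le1\}$ centered at the punctures and write $z=e^{-x+i\theta}$. We take $\gamma$ equal to $dx^2+d\theta^2$ on these ends, so that $\int_MK_\gamma\,dA=2\pi\chi(M)$. On a given end, set
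$$
L(x,t)=\int_0^{2\pi}V\,d\theta,\qquad F(x,t)=\int_0^t\!\int_0^{2\pi}\log V\,d\theta\,ds .
$$
By (\ref{eq:U}), we have $F_{xx}=L(x,t)-L(x,0)$.

\subsection{Integrated cone angles}

\begin{lemma}
\label{cusp}
Let $t_1<T_{\max}$. For $t\le t_1$, the following hold.

{\em (a)} $V\ge ct/x^2$ for $x\ge1$, where $c=c(t_1)>0$.

{\em (b)} The area of $g_{\max}(t)$ is $A_{\max}(t)=\area g_0-4\pi\chi(M)t$.

{\em (c)} $F(x,t)=o(x)$ as $x\to\infty$.
\end{lemma}

\begin{proof}
(a) Modify $g_{\max}(t_1)$ in $\{0<x<1\}$ so that it agrees with the hyperbolic metric $\gamma/x^2$ near $x=0$. The result is a complete metric on the punctured disk with curvature bounded below. By Yau's Schwarz lemma \cite{yau}, such a metric is at least a constant multiple of the hyperbolic one. This gives (a) at time $t_1$, and Theorem \ref{maximal}(b) gives it at earlier times.

(b) Let $\overline F(x)$ and $\overline L(x)$ be the integrals of $F$ and $L$ over $0\le t\le t_1$. Jensen's inequality gives $\overline L\ge\pi t_1\exp\bigl(\overline F/(\pi t_1^2)\bigr)$. For $x\ge1$, put
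$$
Y(x)=\overline F(x)-t_1\int_1^x\!\int_y^\infty L(y',0)\,dy'\,dy .
$$
The subtracted term is non-negative, and its derivative tends to $0$ because $g_0$ has finite area. Thus $Y''=\overline L\ge\pi t_1\exp\bigl(Y/(\pi t_1^2)\bigr)$. If $Y'$ were positive somewhere, $Y$ would blow up at a finite value of $x$. Hence $Y'\le0$, and so $\overline L$ is integrable. By (a), $Y\ge-o(x)$. It follows that $Y'\to0$ and $\overline F{}'\to0$ as $x\to\infty$.

Now integrate (\ref{eq:U}) twice in time and over $M$ with its ends cut off at height $x$. The boundary terms are the numbers $\overline F{}'(x)$. Letting $x\to\infty$, we find
$$
\int_0^{t_1}\bigl(A_{\max}(t)-\area g_0+4\pi\chi(M)t\bigr)\,dt=0 .
$$
As $t_1$ is arbitrary, (b) holds for almost every $t$. Since $A_{\max}(t)/t$ is monotone, it holds for every $t$.

(c) By (b), $F_{xx}$ is integrable, so $F/x$ has a limit. The limit is non-negative by (a). If it were positive, Jensen's inequality would contradict the integrability of $\overline L$.
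\end{proof}

Let $p$ be the Green potential on a coordinate disk of a finite measure $m$ with no atom at the center. Its mean over the circle $|z|=e^{-x}$ is $\frac1{2\pi}\int\min(x,\log\frac1{|\zeta|})\,dm(\zeta)=o(x)$. We also have
\begin{equation}
\label{eq:circles}
\liminf_{x\to\infty}\ \frac1x\max_{|z|=e^{-x}}p=0 .
\end{equation}
Indeed, $\max_{|z|=r}p\le\frac1{2\pi}\int\log\frac{2}{|r-|\zeta||}\,dm(\zeta)$. The average of this integrand over $R<r<2R$ is at most $C+\min(\log\frac1R,\log\frac1{|\zeta|})$, and (\ref{eq:circles}) follows by dominated convergence.

\begin{lemma}
\label{expansion}
For a weak flow, the integrated cone angles exist and satisfy {\em (\ref{eq:area})}. They are non-decreasing, right-continuous and vanish at $0$. For each $t$, on the $j$-th end,
\begin{equation}
\label{eq:expansion}
W(t)=\frac{\Theta_j(t)}\pi\,x-p+O(1),\qquad x\to\infty,
\end{equation}
where $p\ge0$ is the Green potential of $\Delta W(t)\,dA$ on the coordinate disk.
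\end{lemma}

\begin{proof}
The measure $\Delta W(t)\,dA\le V(t)\,dA$ is finite. The function $W(t)+p$ is non-negative and harmonic on the punctured disk, so B\^ocher's theorem gives (\ref{eq:expansion}) with some coefficient $\Theta_j(t)\ge0$. Taking circular means,
$$
\Theta_j(t)=\lim_{x\to\infty}\frac1{2x}\int_0^{2\pi}W(t)\,d\theta .
$$
This is non-decreasing in $t$, and it agrees with (\ref{eq:theta}) by Lemma \ref{cusp}(c).

The distributional Laplacian of $W(t)$ on $X$ has total mass zero. Therefore $\int_M\Delta W(t)\,dA=2\sum_j\Theta_j(t)$, which is (\ref{eq:area}). By Lemma \ref{cusp}(b) and Scheff\'e's lemma, $t\mapsto V(t)$ is continuous in $L^1$. Since $0\le\Delta W\le V$ and $W$ is right-continuous, $\sum_j\Theta_j$ is right-continuous. By monotonicity, so is each term.
\end{proof}

\subsection{A barrier}

For the rest of the section, we fix functions $\Theta_j$ as in Theorem \ref{punctured}(ii) and a time $t_1<T$. The integrated cone angles of a Ricci flow qualify, since its area is positive. Let $x_j\ge0$ be a smooth function supported on the $j$-th end and equal to $x$ for $x\ge1$.

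\begin{lemma}
\label{barrier}
There are $\kappa,\eta\in(0,1)$, with $t_1+\kappa<T$, and a supersolution $Q$ on $M\times[0,t_1]$ such that
$$
Q\ge\frac1\pi\sum_j\bigl(\Theta_j(t+\kappa)+\kappa\bigr)x_j,\qquad \Delta Q\le(1-\eta)V,\qquad \dot Q\ge0 .
$$
\end{lemma}

\begin{proof}
The right side of (\ref{eq:area}) is positive and lower semicontinuous, so it is bounded away from $0$ on compact intervals. For small $\kappa$, we therefore have $2\sum_j(\Theta_j(t+2\kappa)+\kappa)<A_{\max}(t)$ on $[0,t_1]$. By mollification, choose smooth non-decreasing functions $q_j$ with
$$
\Theta_j(t+\kappa)+\kappa\le q_j(t)\le\Theta_j(t+2\kappa)+\kappa .
$$
By compactness of $[0,t_1]$, there is a compactly supported cutoff $0\le\zeta\le1$ with $2\sum q_j<\int\zeta V\,dA$ on this interval. Let $f=c(t)\zeta V$, where $c(t)$ is chosen so that $\int f\,dA=2\sum q_j$. Then $f\le(1-\eta)V$ for some $\eta\in(0,1)$.

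Since $\int\Delta x_j\,dA=2\pi$, the compactly supported function $f-\frac1\pi\sum q_j\Delta x_j$ has integral zero. It thus equals $\Delta B$ for a function $B$ that is smooth on $X\times[0,t_1]$. Take
$$
Q=\frac1\pi\sum_jq_jx_j+B+C(1+t),
$$
with $C$ so large that $B+C\ge0$ and $\dot Q\ge\log(1/\eta)$. Then $\Delta Q=f\le V(1-e^{-\dot Q})$.
\end{proof}

\subsection{Uniqueness}
\label{sec:uniq}

The expansion (\ref{eq:expansion}) need not be uniform in $t$. Dilating time lets us use it at only finitely many instants. Given $\lambda>1$ and $0<t_0<t_1$, we call a finite set $\Sigma\subset[t_0,\lambda t_1]$ a {\em net} if it meets $[t,\lambda t]$ for every $t\in[t_0,t_1]$. A net can be chosen to avoid any countable set.

Let $W^1,W^2$ be weak flows with integrated cone angles $\Theta_j$, and let $W^1_n,W^2_n$ be their approximations. Fix $0<\varepsilon<1$. Take $\lambda>1$ close to $1$ and a small regular time $t_0$ such that, for all $j$,
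$$
(\lambda-1)t_1\le\kappa,\qquad(1-\lambda^{-1})\Theta_j(\lambda t_1)\le\varepsilon\kappa/2,\qquad\Theta_j(t_0)\le\varepsilon\kappa/2 .
$$
Let $\Sigma$ be a net of times that are regular for both flows. By (\ref{eq:dilation}),
$$
S_n(t)=(1-\varepsilon)\lambda^{-1}W_n^2(\lambda t)+\varepsilon Q(t)
$$
is a supersolution. If $t\in[t_0,t_1]$ and $\sigma\in\Sigma\cap[t,\lambda t]$, monotonicity in time gives
$$
W^1_n(t)-S_n(t)\le W^1_n(\sigma)-(1-\varepsilon)\lambda^{-1}W^2_n(\sigma)-\varepsilon Q(t).
$$
If $t\le t_0$, the left side is at most $W_n^1(t_0)-\varepsilon Q(t)$. Insert (\ref{eq:expansion}) and the lower bound for $Q$, noting that $\sigma\le t+\kappa$. In both cases we obtain, on each end and for $x\ge1$,
$$
W^1_n(t)-S_n(t)\le-\frac{\varepsilon\kappa}{2\pi}\,x+p+C+o(1),\qquad0\le t\le t_1 .
$$
Here $p$ is the sum of the potentials of $\Delta W^2(\sigma)\,dA$ over $\sigma\in\Sigma$. The term $o(1)$ tends to $0$ as $n\to\infty$, locally uniformly in $z$ and uniformly in $t$.

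By (\ref{eq:circles}), there are arbitrarily small circles around the punctures on which the right side is negative for large $n$. Apply the comparison principle on the domain bounded by such circles and let $n\to\infty$. We get
$$
W^1(t)\le(1-\varepsilon)\lambda^{-1}W^2(\lambda t)+\varepsilon Q(t)
$$
for all but countably many $t<t_1$, and hence for all $t<t_1$ by right-continuity. Letting $\lambda\to1$ and then $\varepsilon\to0$ gives $W^1\le W^2$. By symmetry, $W^1=W^2$.

\subsection{Existence}

Let $M_n$ be $M$ with the sets $\{x\ge n\}$ removed. Let $W_n$ be the classical solution with boundary values $\frac n\pi\,\Theta_j*\rho_n$ on the $j$-th boundary circle.

\medskip

{\em Step 1. Convergence.} For a small $\delta>0$ independent of $n$, the supersolution $(1-\delta)Q$ dominates these boundary values on $[0,t_1]$. Hence
\begin{equation}
\label{eq:slack}
W_n\le(1-\delta)Q .
\end{equation}
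In the same way, for $0<\varepsilon<1$, we have $W_n\le\varepsilon Q$ as long as $\max_j\Theta_j(t)\le\varepsilon\kappa$. Since $t_1$ is arbitrary, Lemma \ref{compactness} yields a weak flow $W$.

\medskip

{\em Step 2. The angles of $W$.} Let $t$ be a regular time at which $\Theta_j$ is continuous. On the $j$-th end, $f_n(x)=\frac12\int_0^{2\pi}W_n(t)\,d\theta$ satisfies $0\le f_n''\le L(x,t)$ and $f_n(n)/n\to\Theta_j(t)$. For $R<x<n$, the slopes of $f_n$ over $[R,x]$ and $[R,n]$ differ by at most $\int_R^\infty L(y,t)\,dy$. Let $n$, $x$ and $R$ tend to infinity, in this order. It follows that the $j$-th integrated cone angle of $W$ is $\Theta_j(t)$. By right-continuity, this holds for every $t$.

\medskip

{\em Step 3. Smoothness.} Assume that the $\Theta_j$ are Lipschitz on $[0,t_1]$. With $w$, $U$ and $\mathcal L$ as in (\ref{eq:L}), consider
$$
Z=\log(t^2/U)+\Lambda(W_n-Q)\qquad\text{on }\overline{M_n}\times(0,t_1],
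$$
where $\Lambda$ is a large constant. We claim that $Z$ is bounded above independently of $n$.

Write $x_*=\sum x_j$. Lemma \ref{cusp}(a) and (\ref{eq:slack}) give
\begin{equation}
\label{eq:Z}
Z\le C+w+\log t+2\log(1+x_*)-\Lambda\delta\kappa\,x_*/\pi .
\end{equation}
On $\partial M_n$ we have $w\le Cx_*$, so $Z\le C$ there if $\Lambda$ is large. Also, $Z\to-\infty$ as $t\to0$.

It remains to consider an interior maximum. Since $K_\gamma$ has compact support, $\mathcal L(-\log U)=2K_\gamma/U\le Ce^w$. By (\ref{eq:L}) and Lemma \ref{barrier}, $\mathcal L(W_n-Q)\le w+1-\eta e^w$. At the maximum, we therefore have
$$
0\le\mathcal LZ\le2/t+Ce^w+\Lambda(w+1-\eta e^w).
$$
For large $\Lambda$ this forces $e^w\le C'/t$, and (\ref{eq:Z}) proves the claim.

Thus $U\ge ct^2e^{-\Lambda Q}$, and Lemma \ref{compactness}(ii) applies. This finishes the proof of Theorem \ref{punctured}.

\section{Background in potential theory}

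From now on, $M$ has a Green's function, normalized by $-\Delta G(o,\cdot)=\delta_o$. In particular, $H$ exists and $T_{\max}=\infty$. The facts recalled here can be found in \cite{naim,CC}.

A {\em potential} is a non-negative superharmonic function whose subharmonic minorants are all non-positive. For a continuous potential $p$ and a smooth domain $D\Subset M$, let $p_D$ be the harmonic function in $D$ with boundary values $p$. Then $p_D\downarrow0$ as $D\uparrow M$.

By the Riesz decomposition theorem, $W(t)$ has a harmonic majorant if and only if $\int G(o,\cdot)\Delta W(t)\,dA<\infty$, which is condition (\ref{eq:nm}). In that case $h_t-W(t)$ is a potential. By Martin's theorem, $\mu\mapsto P_\mu$ is an order isomorphism from finite positive measures on $\partial_1M$ onto non-negative harmonic functions.

Let $\widehat R^F_h$ denote the balayage of $h$ onto a set $F$. It equals $h$ on $F$ outside a polar set, and it lies below every non-negative superharmonic function that is at least $h$ on $F$. For $\xi\in\partial_1M$, the function $\widehat R^F_{P_\xi}$ is either $P_\xi$ or a potential. In the second case $F$ is {\em minimally thin} at $\xi$. Such points form a Borel set, and $\widehat R^F_{P_\mu}=\int\widehat R^F_{P_\xi}\,d\mu(\xi)$. We use two consequences, for an open set $\Omega$.

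\begin{enumerate}
\item[(P1)] If $\Omega$ is thick at $\mu$-almost every point, then there is a potential $p$ with $p\ge P_\mu$ on $M\setminus\Omega$.
\item[(P2)] If $P_\mu\le\varepsilon+p$ on $M\setminus\Omega$ for a potential $p$, then the set $B$ of points at which $\Omega$ is not thick has $\mu(B)\le\varepsilon$.
\end{enumerate}
For (P1), add to the balayage a potential which is infinite on the exceptional polar set. For (P2), note that $P_{\mu|_B}\le\widehat R^{M\setminus\Omega}_{P_\mu}\le\varepsilon+p$, so that $P_{\mu|_B}\le\varepsilon$.

If $\int_\Omega G(o,\cdot)\,dA_g<\infty$, then $\Omega$ has finite exit time for $g$: take $\tau$ to be the Green potential of $\chi_\Omega\,dA_g$. Whenever $\Omega$ has finite exit time, the Green potential of $dA_g$ relative to $\Omega$ is finite. We may then take $\tau$ to be a potential on $\Omega$ with $\Delta_g\tau=-1$.

\begin{lemma}
\label{exit}
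If an open set has finite exit time for $g_{\max}(t)$ for one $t>0$, then it does for every $t>0$.
\end{lemma}

\begin{proof}
Let $s<t$. The inequality $V(t)\le(t/s)V(s)$ carries the property from $s$ to $t$. For the other direction, put $\Phi=\int_s^t\log\frac{V(r)}{2rH}\,dr\ge0$. Then $\Delta\Phi=V(t)-V(s)-2(t-s)H$. So $\Delta\tau\le-V(t)$ implies $\Delta(\tau+\Phi)\le-V(s)$.
\end{proof}

\section{Nearly-maximal flows}

In this section, we prove Theorem \ref{green}.

\subsection{The initial time}

We first check that a nearly-maximal Ricci flow is also nearly-maximal as a weak flow.

\begin{lemma}
\label{initial}
If a Ricci flow satisfies {\em (\ref{eq:nm})}, then $h_t\to0$ as $t\to0$.
\end{lemma}

\begin{proof}
Fix $0<s<t_1<T$. Let $U^s\gamma$ be the maximal flow which starts from $g(s)$ at time $s$. By Theorem \ref{maximal}, $2(t-s)H\le U^s\le V$. The function
$$
W^s(t)=W(s)+\int_s^t\log\frac{V}{U^s}
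$$
solves (\ref{eq:lag}) for $t\ge s$, and $W^s(t)\ge W(s)$.

\medskip

{\em Step 1. $W^s(t_1)\to0$ as $s\to0$.} Let $H_D\gamma$ be the hyperbolic metric of a smooth domain $D\Subset M$. The function $b=\log(H_D/H)\ge0$ tends to infinity at $\partial D$ and satisfies $\Delta b=2H(e^b-1)$. We claim that
$$
W^s(t)\le\max_{\overline D}W(s)+(t-s)b\qquad\text{on }D\times[s,t_1].
$$
If not, then for small $\delta>0$, the function $W^s-(t-s)(b+\delta)$ attains its maximum in $D\times(s,t_1]$. There $\dot W^s>b$, and so
$$
(t-s)\Delta b\ge\Delta W^s=U^s\bigl(e^{\dot W^s}-1\bigr)>2(t-s)H(e^b-1),
$$
a contradiction. Now let $s\to0$ and then $D\uparrow M$, so that $b\downarrow0$.

\medskip

{\em Step 2.} Let $p=h_s-W(s)$. For $s\le t\le t_1$,
$$
W(t)-W^s(t)\le W(t_1)-W(s)\le h_{t_1}-h_s+p .
$$
The comparison principle on $D$ allows us to replace $p$ by $p_D$ in the bound for $W-W^s$. Letting $D\uparrow M$, we get $W(t_1)\le W^s(t_1)+h_{t_1}-h_s$. By Step 1, $W(t_1)\le h_{t_1}-\lim_{s\to0}h_s$. The limit is a non-negative harmonic function, and it must vanish because $h_{t_1}$ is the least harmonic majorant of $W(t_1)$.
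\end{proof}

\subsection{Uniqueness}

Let $W^1,W^2$ be nearly-maximal weak flows with the same deficiency measure. For all but countably many $t$, they have the same least harmonic majorant $h_t$. Take $\lambda>1$ and $0<t_0<t_1<\lambda t_1<t_2<T$, and let $\Sigma$ be a net as in Section \ref{sec:uniq}. We choose $t_0$, $t_2$ and the points of $\Sigma$ to be regular times at which the majorants agree. Set
$$
k=h_{t_0}+(1-\lambda^{-1})h_{t_2},\qquad p=\sum_{\sigma\in\Sigma}\bigl(h_\sigma-W^2(\sigma)\bigr).
$$
Then $k$ is harmonic and $p$ is a continuous potential. If $t\in[t_0,t_1]$ and $\sigma\in\Sigma\cap[t,\lambda t]$, then
$$
W^1_n(t)-\lambda^{-1}W^2_n(\lambda t)\le W^1_n(\sigma)-\lambda^{-1}W^2_n(\sigma)\le k+p+o(1).
$$
If $t\le t_0$, the left side is at most $W_n^1(t_0)\le k+o(1)$. The errors are uniform in $t$ and locally uniform in $z$.

By (\ref{eq:dilation}) and the comparison principle, we may replace $p$ by $p_D$ on $D\times[0,t_1]$. Letting $n\to\infty$ and $D\uparrow M$, and using right-continuity, we obtain $W^1(t)\le\lambda^{-1}W^2(\lambda t)+k$ for $t<t_1$. As $t_0\to0$ and $\lambda\to1$, this becomes $W^1\le W^2$. By symmetry, Theorem \ref{green}(i) follows.

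\subsection{An area estimate}

The next lemma is the reason why one set $E$ serves for all times. It bounds the area of the whole region where the lag grows, even though different points may lose their area at different moments.

\begin{lemma}
\label{area-estimate}
Let $W$ be a nearly-maximal weak flow, let $0<s<t$ be regular times and let $\varepsilon>0$. Then $\Omega=\{W(t)-W(s)>\varepsilon\}$ satisfies
$$
\int_\Omega G(o,\cdot)\,V(t)\,dA\le\frac{h_t(o)}c,\qquad c=\frac st\bigl(1-e^{-\varepsilon/(t-s)}\bigr).
$$
\end{lemma}

\begin{proof}
Put $a=\varepsilon/(t-s)$ and form the Legendre transform in time
$$
W_n^*(z)=\max_{s\le r\le t}\bigl(W_n(z,r)-a(r-s)\bigr).
$$
This function is continuous and subharmonic, and $0\le W_n^*\le W_n(t)$.

Let $z$ lie in the open set $\Omega_n=\{W_n(t)-W_n(s)>\varepsilon\}$. The maximum is then attained at some $r\in(s,t]$, where $\dot W_n(z,r)\ge a$. By (\ref{eq:lag}) and Theorem \ref{maximal}(b),
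$$
\Delta W_n(z,r)\ge(1-e^{-a})V(z,r)\ge c\,V(z,t).
$$
So at each point of $\Omega_n$, the function $W_n^*$ is touched from below by a smooth function whose Laplacian at that point is at least $cV(t)$. If $\Delta q=c'V(t)$ on a disk in $\Omega_n$ with $c'<c$, then $W_n^*-q$ has no local maximum. The same holds after a harmonic function is added to $q$, so $W^*_n-q$ is subharmonic. Therefore $\Delta W_n^*\ge cV(t)\chi_{\Omega_n}$ as measures.

Let $D\Subset M$ be a smooth domain containing $o$, with Green's function $G_D$ and harmonic measure $\omega_D$ seen from $o$. The Riesz formula gives
$$
c\int_{D\cap\Omega_n}G_D(o,\cdot)\,V(t)\,dA\le\int_{\partial D}W_n^*\,d\omega_D\le\int_{\partial D}W_n(t)\,d\omega_D .
$$
The limit of the right side is at most $h_t(o)$. Every point of $\Omega$ lies in $\Omega_n$ for large $n$. It remains to apply Fatou's lemma and let $D\uparrow M$.
\end{proof}

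\begin{corollary}
\label{necessity}
There are countably many sets $\Omega$ as in Lemma \ref{area-estimate} such that $\nu$ is concentrated on $E\times(0,T)$, where $E$ is the set of points at which at least one of them is thick.
\end{corollary}

\begin{proof}
Take regular times $0<s<t$ at which $r\mapsto h_r(o)$ is continuous. Then $\mu=\mu_t-\mu_s$ is the projection of $\nu$ restricted to $\partial_1M\times(s,t]$. With $p=h_t-W(t)$, we have $W(t)-W(s)\ge P_\mu-p$. Hence $P_\mu\le\varepsilon+p$ outside $\Omega$. By (P2), $\Omega$ is thick outside a set of $\mu$-measure at most $\varepsilon$. Now use sequences $\varepsilon\to0$, $s\to0$ and $t\to T$.
\end{proof}

By Lemmas \ref{area-estimate} and \ref{exit}, each of these sets has finite exit time for $g_{\max}(1)$. This proves the necessity in Theorem \ref{green}(ii).

\subsection{Existence}

Let $\nu$ be concentrated on $\bigl(\bigcup_kE_k\bigr)\times(0,T)$, where each $E_k$ is a Carleson set of $g_0$ with open set $\Omega_k$. In this subsection, we put $\mu_t=\nu(\,\cdot\times(0,t])$ and $h_t=P_{\mu_t}$.

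Exhaust $M$ by smooth domains $M_n\Subset M$. Let $W_n$ be the classical solution with boundary values $h*\rho_n$, the convolution being in time. By subharmonicity, $W_n(t)\le h_t$. Since $h_t\to0$ as $t\to0$, Lemma \ref{compactness} gives a nearly-maximal weak flow $W$ with $W(t)\le h_t$. Let $P_{\tilde\mu_t}$ be the least harmonic majorant of $W(t)$, so that $\tilde\mu_t\le\mu_t$.

\medskip

{\em Step 1. No mass is lost.} Fix $k$, a regular time $t$ and $s<t$. Let $f=P_{\mu_s|_{E_k}}$. By (P1), there is a potential $p$ on $M$ with $p\ge f$ outside $\Omega_k$. By Lemma \ref{exit}, there is a potential $\tau$ on $\Omega_k$ with $\Delta\tau=-V(t)$. Since $\Delta W_n\le V$, the function
$$
W_n(t)+\tau+p-f
$$
is superharmonic on $\Omega_k\cap M_n$. For large $n$, its lower limits at the boundary are non-negative. Indeed, $W_n(t)\ge h_s\ge f$ on $\partial M_n$, while $p$ is lower semicontinuous and at least $f$ on $\partial\Omega_k$. So the function is non-negative. Letting $n\to\infty$,
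$$
f-p-P_{\tilde\mu_t}\le\tau\qquad\text{on }\Omega_k .
$$
The left side is subharmonic and $\tau$ is a potential, so the left side is non-positive on $\Omega_k$. It is also non-positive outside $\Omega_k$. Thus $f-P_{\tilde\mu_t}\le p$ on $M$, which implies $f\le P_{\tilde\mu_t}$.

As $k$ is arbitrary, $\mu_s\le\tilde\mu_t\le\mu_t$ for all $s<t$. Hence $W$ has deficiency measure $\nu$.

\medskip

{\em Step 2. Smoothness.} If $\nu\le\omega\otimes dt$, then $\dot W_n\le P_\omega$ on $\partial M_n$. The function $\underline U=2tHe^{-P_\omega}$ satisfies
$$
\partial_t\underline U\le2H=\Delta\log\underline U-2K_\gamma .
$$
It lies below $Ve^{-\dot W_n}$ on $\partial M_n$, and on all of $M_n$ for small $t$. By the maximum principle for (\ref{eq:U}), it lies below $Ve^{-\dot W_n}$ everywhere. This means that $\dot W_n\le P_\omega+\log\frac{V}{2tH}$, so Lemma \ref{compactness}(ii) applies. Theorem \ref{green} is proved.

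\section{The unit disk}

On $\mathbb D$, we take $\gamma=|dz|^2$ and $o=0$, so that $P_\xi$ is the Poisson kernel. Under the hypothesis of Theorem \ref{disk}, $V(t)\asymp(1-|z|)^{-2}$ for each $t>0$. Therefore $\int_\Omega G(0,\cdot)V(t)\,dA$ is finite if and only if
\begin{equation}
\label{eq:hyp-area}
\int_\Omega\frac{dA(z)}{1-|z|}<\infty .
\end{equation}
In view of Theorem \ref{green} and Corollary \ref{necessity}, Theorem \ref{disk} follows from the next lemma. Its second part is a variant of \cite[Lemma 4.1]{IN}.

\begin{lemma}
{\em (i)} For each Beurling-Carleson set $E$, there is an open set which satisfies {\em (\ref{eq:hyp-area})} and is thick at every point of $E$.

{\em (ii)} If an open set $\Omega$ satisfies {\em (\ref{eq:hyp-area})}, then the points at which it is thick can be covered by countably many Beurling-Carleson sets.
\end{lemma}

\begin{proof}
(i) Let $\Omega$ be the union of the horodisks $\{P_\xi>1\}=\{|z-\xi/2|<1/2\}$ over $\xi\in E$. The balayage of $P_\xi$ onto $\mathbb D\setminus\Omega$ is at most $1$, so $\Omega$ is thick at $\xi$. If $re^{i\theta}\in\Omega$, then $1-r\gtrsim\dist(e^{i\theta},E)^2$. Integrating in polar coordinates gives (\ref{eq:hyp-area}).

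(ii) Normalize the circle to have length $1$. For a half-open dyadic arc $I$, let
$$
T_I=\{z:\ z/|z|\in I,\ |I|/2\le1-|z|<|I|\}.
$$
Call $I$ {\em heavy} if $\Omega$ covers at least half of the area of $T_I$, and {\em light} otherwise. The boxes $T_I$ are disjoint, so (\ref{eq:hyp-area}) gives $\sum_{I\text{ heavy}}|I|<\infty$.

Suppose that $\Omega$ is thick at $\xi$. By (P1), some potential $p$ is at least $P_\xi$ outside $\Omega$. If $I$ is a light arc containing $\xi$, then $\int_{T_I}p\,dA\gtrsim|I|$. However, the circular means of a potential tend to $0$, so $\int_{T_I}p\,dA=o(|I|)$ as $|I|\to0$. Thus $\xi$ lies in only finitely many light arcs.

It follows that $\xi\in E_m$ for some $m$, where $E_m$ is the set of points all of whose dyadic arcs of generation at least $m$ are heavy. For $k\ge m$, the $2^{-k}$-neighbourhood of $E_m$ is covered by the triples of the heavy arcs of generation $k$. Hence
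$$
\sum_{k\ge m}\bigl|\{\dist(\cdot,E_m)<2^{-k}\}\bigr|\le3\sum_{I\text{ heavy}}|I|<\infty .
$$
For non-empty $E_m$, this says that $\log\dist(\cdot,E_m)$ is integrable, so the closure of $E_m$ is a Beurling-Carleson set.
\end{proof}

\end{document}
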